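# Larman's exponential bound on the diameter of polytopes is necessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Larman proved in 1970 that a $d$-polytope with $n$ facets has diameter at most $2^{d-3}n$. We show that the exponential dependence on $d$ cannot be removed. There is an absolute constant $c>1$ such that, for every large $d$ and all sufficiently large $n$, some $d$-polytope with at most $n$ facets has diameter at least $c^dn$.

## 1. Introduction

Let $\Delta(d,n)$ be the largest graph diameter of a $d$-polytope with at most $n$ facets. The maximum is attained by simple polytopes, and gluing two of them gives $\Delta(d,n_1+n_2-d)\ge\Delta(d,n_1)+\Delta(d,n_2)-1$ [San12, §6]. By Fekete's lemma,
$$\Delta_d:=\lim_{n\to\infty}\frac{\Delta(d,n)}{n}=\sup_{n>d}\frac{\Delta(d,n)-1}{n-d}.\tag{1}$$
Taking prisms shows that $\Delta_d$ is nondecreasing. The Hirsch conjecture predicted $\Delta_d\le1$.

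**Previous results.** Larman [Lar70] proved $\Delta_d\le 2^{d-3}$, and Barnette [Bar74] improved the constant factor. See [BM26] for recent related upper bounds.

Santos [San12] proved that $\Delta_d>1$ for large $d$, and Matschke, Santos and Weibel [MSW15] enlarged the excess. The drums of linear width of Davies et al. [DGR+25] give $\Delta_d\ge 17/16-o(1)$.

Chen and Wiebe [CW26] report that OpenAI has recently constructed polytopes whose diameter is superpolynomial in $n$. I know that work only through their description and do not use it. By (1), it implies that $\Delta_d$ is not polynomially bounded. An exponential bound does not follow from that statement. Indeed, by the bound $\Delta(d,n)\le n^{\log_2d+2}$ of Kalai and Kleitman [KK92], a polytope certifying $\Delta_d\ge c^d$ needs $\exp(\Omega(d/\log d))$ facets.

**Theorem 1.** *For all $d\ge13$,*
$$\Delta_d\ \ge\ \tfrac14\left(\tfrac54\right)^{\lfloor (d-13)/340\rfloor}.$$
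*Consequently $\Delta_d=2^{\Theta(d)}$.*

Thus the largest factor by which a $d$-polytope can violate the Hirsch bound is $2^{\Theta(d)}$. Hähnle's conjectured bound $dn$ (see [San13]) fails by an exponential factor, even for polytopes.

It also follows that no pivot rule for the primal simplex method can guarantee $2^{o(d)}n$ pivots. In contrast, linear programs can be solved in $O(d^2n)+e^{O(\sqrt{d\log d})}$ expected arithmetic operations [GW96].

The base of the exponential is not optimized. Our polytopes have very many facets, and we make no claim about growth as a function of $n$ alone.

**The idea.** We build polyhedra with a time coordinate in which all relevant edges are short. Given one, we multiply its length per facet by $5/4$ while adding only 170 dimensions.

Take $4M$ *blocks* of facets. Each block can be sorted in two ways, by rows or by columns, into copies of the given polyhedron. It can therefore be used twice to advance time by one *step*. By convexity, a facet used twice remains present in between, and something else must keep the edges on it short.

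To arrange this, we divide the blocks into four *units*.

- The blocks of units 1 and 3 are used one at a time in $2M$ opening steps.
- In each of $M$ middle steps, one block of every unit is used. Unit $j+1$ keeps the edges short on the waiting facets of unit $j$.
- The blocks of units 2 and 4 are used one at a time in $2M$ closing steps.

So $4M$ blocks pay for $5M$ steps. All copies share the same variables, which keeps the increase in dimension constant. States in which a copy is distorted are handled by *helpers* of negligible size.

The middle steps play the role of a drum of linear width [DGR+25]. The other steps play the role of Santos's strong $d$-step theorem, in which each facet pays for one more step. The ratio $5/4$ echoes the unbounded example of Klee and Walkup [KW67]. Reusing facets through set systems with small intersections is in the spirit of [EHRR10]. None of these results is used in the construction.

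## 2. Corridors

A *time* is a pair $(u,v)$ of positive numbers, up to scaling. All inequalities are homogeneous and linear in $(u,v)$ and some *space variables*. Fixing the time gives a *slice*. The norm $|\cdot|$ is the maximum norm. An inequality containing $|\cdot|$ or $\max$ abbreviates the corresponding list of linear inequalities.

A *motion* is a direction in the space variables. A set of inequalities is *rigid* if no nonzero motion preserves all their slacks.

**Definition.** A *corridor* of dimension $d$ with parameters $(L,n,a)$ consists of:

- $L\ge2$ distinct times, called *ticks*;
- inequalities in $(x,u,v)\in\mathbb R^d\times\mathbb R^2$, called *walls*, defining a cone $A$ with bounded slices;
- $n$ linear forms $f_1,\dots,f_n$ in $(x,u,v)$, called *pieces*;
- finitely many *budget forms* in $(x,u,v)$, whose minimum is denoted $b$.

Here $a$ is the total number of walls and budget forms. The *lifted system*, in the space variables $(x,\zeta)$, consists of the walls and the inequalities $\zeta\ge f_r$. A point of it is *admissible* if $b\ge-\max b$ there, where the maximum is over the same slice of $A$. We require:

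- **(C1)** At the first and last ticks there are points with all walls slack and $b>0$.
- **(C2)** On the slice of $A$ at each tick, one budget form is strictly smaller than all the others.
- **(C3)** No rigid subset of the lifted system is tight at admissible points of two different ticks.

**Theorem 2.** *Let $G$ be a corridor of dimension $d\ge5$ with parameters $(L,n,a)$. For every integer $p\ge3$ and every $\epsilon>0$ there is a corridor of dimension $d+170$ with*
$$\frac{n'}{L'}\le\frac45\cdot\frac nL+\frac{10}p+\frac aL+\epsilon,\qquad \frac{a'}{L'}\le(5p^2+1)\frac aL+\epsilon .$$

**Lemma 3.** *A corridor yields a $(2d+3)$-polytope with at most $2n+2a+2$ facets and diameter at least $(L-1)/2$.*

*Proof.* Put $u+v=1$ and restrict time to the interval spanned by the ticks. Choose $C$ with $f_1+C>0$ on this part of $A$. Take two copies $(x^\pm,\zeta^\pm)$ of the lifted system with a common time. For each budget form $b_k$ impose
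$$b_k(x^+)+b_k(x^-)\ge\epsilon(\zeta^++\zeta^-+2C).$$
The result is bounded. By (C1) it is full-dimensional and meets the first and last ticks when $\epsilon>0$ is small. At a tick both copies are admissible, and at most one new inequality is tight, by (C2).

Suppose the relative interior of an edge meets two ticks. The inequalities tight on it have rank $2d+2$ in the space variables. Hence those of one copy have rank $d+1$, contradicting (C3). So each edge changes the number of ticks reached by at most two. ∎

*Proof of Theorem 1 from Theorem 2.* Take the walls $|x|\le u+v$ in $\mathbb R^5$ and the budget form $u+v$. Take $L$ pieces depending only on time, each the unique maximum at one tick. This is a corridor with parameters $(L,L,11)$.

By induction on $k$, for every $\epsilon>0$ there is a corridor of dimension $5+170k$ with $n/L\le(4/5)^k+\epsilon$ and $a/L\le\epsilon$. In the inductive step, choose $p$ first and $G$ second. Since $a\ge1$, we have $L\to\infty$ as $\epsilon\to0$. Lemma 3 and (1) give $\Delta_{13+340k}\ge\frac14(5/4)^k$. ∎

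The rest of the paper proves Theorem 2.

**Lemma 4.** *We may assume that $G$ has the following properties.*

1. *At $x=0$, all walls are slack and $b>0$, for every nonzero $(u,v)\ge0$.*
2. *There is $\delta_G>0$ such that the following holds at each tick, scaled to $u+v=1$. Suppose $(x,\zeta)$ satisfies the lifted system and admissibility up to error $\delta_G$. Then the inequalities that are tight up to $\delta_G$ are linearly independent in $(x,\zeta)$, and they are all tight at one admissible point of that tick.*

*Proof.* Add small generic multiples of $u+v$ to the walls and pieces. Conditions (C1) and (C2) are open. So is (C3), by compactness: a rigid set contains a piece, which bounds $\zeta$. Now every tight set at a tick is independent, and (2) follows by compactness.

For (1), subtract from $x$ the linear function of time through the two points of (C1). Then change time coordinates so that the quadrant is a sector slightly larger than the one spanned by the ticks. ∎

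## 3. The construction

Put $M=p^2$. Fix an $n$-regular bipartite graph of girth greater than 6, with $H$ *rows* and $H$ *columns* as its vertices. Colour its edges properly with $1,\dots,n$. Such graphs exist with $H$ arbitrarily large: take disjoint copies of the bipartite double cover of a regular graph of large girth [ES63], and apply König's edge-colouring theorem.

The remaining constants are chosen in this order:
$$q,\kappa,R,D,\delta;\quad \varepsilon_1,\varepsilon_0,\theta_1,(\lambda_i);\quad N,\varepsilon,K,\theta_2;\quad Z,E_1,E_2,\Lambda;\quad \Gamma_0,\nu,C_*;\quad \eta;\quad \gamma .$$
The symbol $o(1)$ refers to $N\to\infty$. Constants in $O(\eta)$ may depend on everything chosen before $\eta$.

In Sections 3 and 4, "at a tick" includes all times in a small neighbourhood of the tick, independent of $\eta$. This is harmless because we use only open conditions on the time.

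### 3.1 The tube

Take copies $c=1,\dots,5MH$ of $G$, all in the same variables $x$. Divide them into $5M$ *steps* of $H$ consecutive copies. In order, these are the *opening* steps $1,\dots,2M$, then $M$ *middle* steps, then the *closing* steps $2M,\dots,1$.

Put $u_i=N^{8M-2i}$. Let $\alpha_c=q^{c-5MH-1}$ and $\beta_c=q^{-c}$, except that we divide $\alpha_c$ by $u_i$ in opening step $i$, and $\beta_c$ by $u_i$ in closing step $i$. Copy $c$ is $G$ with $(\alpha_cu,\beta_cv)$ substituted for time. Let $b_c$ be its budget, and put $\rho_c=\alpha_cu+\beta_cv$. The walls of all the copies form the *tube*. Their $L'=5MHL$ ticks are the new ticks.

At a tick of copy $c$, the ratio of $\alpha_cu$ to $\beta_cv$ lies between positive constants depending only on $G$. Hence $\rho_{c'}/\rho_c$ is at least a constant times $q$ for every $c'\ne c$.

Take $q$ large. Then the copies occupy disjoint time intervals, in decreasing order of $u/v$. By Lemma 4(1), there are $c_G,C_G>0$ depending only on $G$ such that $b_c(0)\ge c_G\rho_c$ and the following holds.

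**(T)** Suppose $x$ satisfies the walls of copy $c$ at one of its ticks. Then $|x|$ and $b_c(x)$ are at most $C_G\min(u,v)$. For $c'\neq c$, the walls of $c'$ are slack and $b_{c'}(x)>b_c(x)+c_G\rho_{c'}$.

Put $\beta_0=c_Gq^{-5MH}$. Then
$$c_G\rho_c\ \ge\ \beta_0(u/u_i+v),\qquad \beta_0(u+v),\qquad \beta_0(u+v/u_i)\tag{2}$$
for $c$ in opening step $i$, a middle step, or closing step $i$, respectively.

Choose $\kappa\ge2$, independent of $N$, such that $1/\kappa<u/v<\kappa$ at middle ticks, $1<u/(u_iv)<\kappa$ in opening step $i$, and $1<v/(u_iu)<\kappa$ in closing step $i$. Choose $R\ge2$ with $\beta_0R>30C_G$, and put $D=R+2\kappa$.

For each step $S$ choose a positive multiple $U_S$ of $u$ so that the set of values of $U_S/v$ at the ticks of $S$ is independent of $S$. Choose $HL+2$ linear *clock forms* $\psi(\ell,v)$ whose maximum has breakpoints separating these $HL$ values from each other and from all values of $U_S/v$ at ticks outside $S$. This gives:

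**(K)** A clock form that is maximal at a tick of $S$, with $\ell$ close to $U_S$, is not maximal at any other tick with $\ell$ close to $U_S$.

Finally, choose forms $\Omega_S(u,v)$, positive at all ticks, with
$$\Omega_S-\Omega_{S'}>|U_S-U_{S'}|\quad\text{at the ticks of }S,\text{ for all }S'\ne S.\tag{3}$$
They are the linear parts of a sufficiently convex function with breakpoints between the steps.

### 3.2 Blocks

There will be $4M$ blocks. A block is *current* in one middle step and in one opening or closing step. We describe a block for opening step $i$. For closing steps, exchange $u$ and $v$.

Label the rows of the graph by the copies in opening step $i$, and the columns by the copies in the block's middle step. For a row $X$ or column $Y$ with label $c$, define linear maps by
$$T_X(u/u_i,v)=(\alpha_cu,\beta_cv),\qquad T_Y(u,v)=(\alpha_cu,\beta_cv).$$
These maps do not depend on $N$.

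Each row and column of each block has its own vector $\gamma_X$ or $\gamma_Y$ in $\mathbb R^2$, to be chosen from a unit square. Place the squares, independently of $N$, so that the following holds for all choices, with $v=1$. At the ticks of the copy labelling $X$, the value $\langle\gamma_X,(u/u_i,1)\rangle$ exceeds that of every other row by 10. The same holds for columns with $\langle\gamma_Y,(u,1)\rangle$.

The block has a *height* $z$ and a *position* $w=(w',w'')\in\mathbb R^2\times\mathbb R^2$, both defined in §3.3. For each edge $XY$ of colour $r$ we impose
$$z\ge\eta\Big(C_*(u+v)+K\langle\gamma_X,w'\rangle+\langle\gamma_Y,w''\rangle+\varepsilon_0f_r(x,T_Xw'+T_Yw'')\Big).\tag{F1}$$

**Lemma 5.** *For every $m$ there is $\varepsilon_1\in(0,1)$, depending only on $m$, $M$ and the graph, with the following property. Consider $m$ affine subspaces of the space with coordinates $(\hat z_B,\hat w'_B,\hat w''_B)\in\mathbb R^5$ for each block $B$. Then the vectors $\gamma$ can be chosen so that the next statement holds.*

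*Let $V$ be one of the subspaces and $\mathcal E$ a set of edges of blocks. Suppose some point of $V$ satisfies*
$$|\hat w'_B|,|\hat w''_B|\ge\tfrac14,\qquad |\hat z_B-\langle\gamma_X,\hat w'_B\rangle-\langle\gamma_Y,\hat w''_B\rangle|\le\varepsilon_1$$
*for every edge $XY\in\mathcal E$, where $B$ is its block. Then $\mathcal E$ has at most five edges in each block. Moreover $|\mathcal E|\le\dim V_{\mathcal E}$, where $V_{\mathcal E}$ is the projection of $V$ to the blocks meeting $\mathcal E$.*

*Proof.* It suffices to exclude the pairs $(V,\mathcal E)$ with $|\mathcal E|>\dim V_{\mathcal E}$ and at most six edges per block. Such an $\mathcal E$ is a forest.

Fix a point of $V_{\mathcal E}$ with all $\hat w'_B,\hat w''_B$ nonzero. Root each tree. The exact equations can be solved one edge at a time by adjusting the vector at the child. So they are $|\mathcal E|$ independent affine conditions on $\gamma$. The same adjustment shows that an approximate solution, as in the statement, is within an absolute constant times $\varepsilon_1$ of an exact one.

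The $\gamma$ that solve the equations exactly at some such point therefore form a semialgebraic set of positive codimension. By quantifier elimination, it lies in the zero set of a nonzero polynomial whose degree is bounded independently of $V$. Multiply these polynomials over all pairs.

By compactness, every nonzero polynomial of bounded degree has a point of the unit cube at distance at least a fixed positive number from its zero set. Take that point as $\gamma$, and take $\varepsilon_1$ small. ∎

We use this in Section 5 with an $m$ depending only on $p,H,L$. Choose $\varepsilon_0>0$ so that the term $\varepsilon_0f_r$ in (F1) has absolute value at most $\varepsilon_1$ whenever $|x|\le C_G+1$ and $|w|\le D+1$.

At a tick of copy $c$, with $v=1$, call a current block *aligned* if
$$|w-(u/u_i,1,0,0)|\le4\theta_1\ \text{ (opening step)},\qquad |w-(0,0,u,1)|\le9\theta_2\ \text{ (middle step)}.$$

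**Lemma 6.** *There is $\theta_1\in(0,\frac1{10})$, independent of $N$ and $K\ge1$, such that the following holds for all sufficiently small $\theta_2$, depending on $K$. Let $x$ lie in the tube. In an aligned block, only edges at the vertex labelled $c$ can be tight. For a number $\bar\zeta$ independent of $r$, their inequalities read*
$$\bar\zeta\ge f_r(x,\alpha_cu,\beta_cv)+\mathrm{err}_r\quad(r=1,\dots,n),\qquad|\mathrm{err}_r|<\delta_G\rho_c/2 .$$

*Proof.* In the opening case, the row term of the current row exceeds the others by $9K$. The column terms are $O(\theta_1)$ and the last term is at most 1 in absolute value. So only that row can be tight. Along it the row term is constant. After division by $\eta\varepsilon_0$, the error is $O(\theta_1/\varepsilon_0)$, while $\rho_c\ge q^{-5MH}$. The middle case is the same, with error $O(K\theta_2/\varepsilon_0)$. ∎

### 3.3 Units

There are four units, indexed by $j\in\mathbb Z/4$. We describe the odd ones and write their formulas with $v=1$. For the even ones, exchange $u$ with $v$ and opening with closing.

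A unit has indices $i=1,\dots,2M$. The odd indices are *real* in units 1 and 2, and the even indices are real in units 3 and 4. The other indices are *dummies*.

Each real index $i$ carries a block that is current in opening step $i$. The real indices, in increasing order, are also matched with the middle steps in increasing order of $u$. So one block is current in each opening or closing step, and four are current in each middle step.

Choose $-R=y_0<y_1<\dots<y_{2M}=2\kappa$ so that the ticks of the middle step matched with $i$ have $u\in(y_{i-1},y_i)$. Choose $\delta\in(0,1)$ so that, in every unit, these numbers are more than $3\delta$ from each other and from the middle ticks. Put
$$\varphi_i(y)=\frac{10}\delta\sum_{l=1}^{i-1}(y-y_l).$$
These functions have two immediate properties.

- **(S1)** If $y$ is within $2\delta$ of a middle tick, then $\varphi_i(y)$ for the current $i$ exceeds all the others by 10.
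- **(S2)** In any initial segment of indices, those with $\varphi_i(y)$ within 2 of the maximum are a single index or two consecutive ones. If there are two, then $-R<y<2\kappa$.

Let $\Phi=5+2\max|\varphi_i(y)|$, with the maximum over all units, indices and $y\in[-R,2\kappa]$. Put $\Sigma=R(1+\kappa)(\Phi+10^5D+1)$. Choose positive numbers $\lambda_i$ with
$$\lambda_i\Sigma<\lambda_{i+1}\theta_1,\qquad\lambda_{2M}\Sigma p^2<\tfrac1{10}.\tag{4}$$
Now take $N$ large. Put $\varepsilon=N^{-8M}$ and $K=1/(\varepsilon\delta)$. Choose $\theta_2\le\theta_1$ as in Lemma 6, with $20\theta_2<\varepsilon\delta$.

The unit has twelve variables: $h,s,\xi,\sigma\in\mathbb R$ and $\pi,\omega\in\mathbb R^4$. Define
$$y=u-s,\qquad\tau_i=u/u_i,\qquad w_i^*=(\tau_i,1,0,0),$$
$$z_i=h-\varphi_i(y)+N^i\xi+\tau_i,\qquad w_i=(0,0,y,1)+\pi+N^i\omega,$$
$$\sigma_i=10^5D+N^i\sigma+2\tau_i,\qquad g_i=\frac{N^i\xi+\Phi(1+\tau_i)+\sigma_i}{\Phi+10^5D+1}.$$
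Block $i$ has height $z_i$ and position $w_i$. We impose:

- **(U1)** $|(\xi,\sigma,\pi,\omega)|\le N^{-2M-1}s$.
- **(U2)** $-R\le y\le2\kappa$, and $|\pi_k|\le10^kD$ for $k=1,\dots,4$.
- **(U3)** For all $i$: $\ \sigma_i\ge|w_i-w_i^*|$, $\ N^i\xi+\Phi(1+\tau_i)\ge0$, and $g_i\le R(1+\tau_i)$.
- **(U4)** For all $i$: $z_i\ge0$.
- **(U5)** For real $i$, in each of the four coordinates,
$$\big(-D,\ \varepsilon(u-w_{i,3}-\delta),\ -D,\ \tfrac12-\tau_i\big)-z_i/\lambda_i\ \le\ w_i\ \le\ D+z_i/\lambda_i .$$
- **(U6)** For real $i<m$: $z_i+z_m\ge\lambda_m(\sigma_m-\theta_1)$.

Block $i$ has an *alarm* for its opening step and another for its middle step. They are, respectively,
$$\mu_i=\lambda_i(\sigma_i-2\theta_1)-z_i,\qquad\mu_i'=\lambda_1(s-\theta_2)-z_i .$$
An alarm *rings* if it is at least $\lambda_1\theta_2$. It is *current* during its own step.

**Lemma 7.** *Assume* (U1)–(U6).

1. *At a tick of opening step $m$, we have $\sigma_m\le\Sigma$, and* (U1) *is slack. For $i\neq m$,* (U3) *is slack and $g_i<1+\tau_i$. For $i<m$,*
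$$z_i=h-\varphi_i(y)+o(1),\quad w_i=(0,0,y,1)+\pi+o(1),\quad\sigma_i=10^5D+o(1).\tag{5}$$
*For $i>m$, we have $z_i>1$, the inequalities* (U4)–(U6) *involving $i$ are slack, and $\mu_i<0$ if $i$ is real.*
2. *At middle and closing ticks, $\pi=o(1)$. For all $i$, equation* (5) *holds,* (U3) *is slack and $g_i<1+\tau_i$. In* (U2), *only $y\ge-R$ can be tight.*
3. *If a current alarm is nonnegative, then the other alarms of the same kind in that unit are negative.*

*Proof.* (1) Since $1<\tau_m<\kappa$, condition (U3) for $m$ gives $\sigma_m\le\Sigma$. Together with (U2), it bounds $N^m(\xi,\sigma,\omega)$ independently of $N$. This gives (5). For $i>m$, we have $\tau_i\ge N^{2(i-m)}$ and $N^i(\xi,\sigma,\omega)=o(\tau_i)$. Also $z_m\ge0$ bounds $h$ from below, so $z_i\ge\tau_i/2$. Finally $s\ge N^{4M}-2\kappa$. The remaining claims follow by substitution.

(2) Here $s\le R+\kappa$. So (U1) makes $\pi$ and every $N^i(\xi,\sigma,\omega)$ equal to $o(1)$. Also $\tau_i=o(1)$ and $y\le u<\kappa$.

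(3) If $\mu_m\ge0$, then (U6) gives $z_i\ge\lambda_m\theta_1>\lambda_i\Sigma$ for real $i<m$. So $\mu_i<0$. If $\mu'_m\ge0$, then $z_m<1$. By (5) and (S2), every other real index has $z_i\ge1>\lambda_1s$. ∎

### 3.4 Coupling the units

By (U1) and (U2), all variables of a unit except $h$ are bounded on each slice. Choose $Z$ so that two things hold at all ticks. First, (U1)–(U4) imply $h>-Z(u+v)$. Second, if $h\ge Z(u+v)$, then (U4)–(U6) are slack, all alarms are negative, and every $z_i>u+v$. In that case we call the unit *off*.

Let $h_j,s_j$ be the variables $h,s$ of unit $j$. Impose the following for odd $j$, and the same with $u,v$ exchanged for even $j$.

- **(J1)** $h_j+Z(u+v)-\Lambda s_{j+1}\ge\max\{0,E_2(v-2\kappa u)\}$.
- **(J2)** $h_j+h_{j+2}\ge E_1(2\kappa v-u)$.
- **(J3)** For each middle step, $z+\tilde z\ge\lambda_1(3\theta_2v-s_j)$, where $z,\tilde z$ are the heights of that step's blocks in units $j,j+1$.

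Taking $Z\ll E_1\ll E_2\ll\Lambda$ gives the following.

- **(P1)** At opening ticks the even units are off. At closing ticks the odd units are off. In both cases (J2) and (J3) are slack.
- **(P2)** At middle ticks, at least one of the units $j,j+2$ is off. If unit $j+1$ has $s\ge\theta_2$, then unit $j$ is off and the inequality (J2) containing $h_j$ is slack.

When its right side is 0, (J1) can be tight only if $s_{j+1}>0$.

### 3.5 Helpers

Each unit has two helpers. One serves the $M$ opening steps of its real indices, with the alarms $\mu_i$. The other serves the $M$ middle steps, with the alarms $\mu_i'$. Write $\mu_S$ for the alarm of a served step $S$.

Assign to the $p^2$ served steps triples $(t_k(S))_{k\in\mathbb Z/3}$ in $\{1,\dots,p\}^3$, any two of which agree in at most one place. The triples $(t,t',t+t')$ modulo $p$ will do.

A helper has fifteen variables: for each $k\in\mathbb Z/3$, numbers $\ell_k,e_k$ and the coefficients of a polynomial $P_k$ of degree at most 2. For all $k$, all served $S$, all $t\in\{1,\dots,p\}$ and all clock forms $\psi$, impose:

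- **(H1)** $e_k\ge\Omega_S+|\ell_k-U_S|$.
- **(H2)** $P_{k-1}(t_{k-1}(S))+P_k(t_k(S))\ge\nu(e_k-\Omega_S)$.
- **(H3)** $P_k(t)\ge\mu_S\,(t-t_k(S))^2$.
- **(H4)** $P_k(t)\ge\max\{0,\pm(2\kappa v-u)\}$, with $+$ for the opening helper and $-$ for the middle helper.
- **(F2)** $P_k(t)\ge\eta\big(C_*(u+v)+\psi(\ell_k,v)\big)$.

For even units, exchange $u,v$ in (H4), but keep the same $U_S$, $\Omega_S$ and clock forms.

By (H4) and (4), the inequalities (H3) of an odd unit's middle helper are slack at opening ticks. Those of its opening helper are slack at all other ticks. The symmetric statements hold for even units.

The $4\cdot12+8\cdot15=168$ variables of the units and helpers are the *outer variables*.

### 3.6 The budget

For a step $S$, let $\Gamma_S$ be $\beta_0/10$ times a sum of four terms, one per unit. An odd unit contributes $g_i$ if $S$ is opening step $i$, and $s$ otherwise. An even unit contributes $g_i$ if $S$ is closing step $i$, and $s$ otherwise.

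Let $\Gamma_0$ be a small positive multiple of the sum of all the forms $h_j+Z(u+v)$, $P_k(t)$ and $e_k$. All terms of $\Gamma_S$ and $\Gamma_0$ are nonnegative at ticks. Impose

- **(W)** $\Gamma_0\le4C_G(u+v)$.

Let $\mathcal K$ be the cone defined by the tube and the inequalities (U), (J), (H), (W). Its slices at ticks are bounded. Apart from the tube it has $m_0$ inequalities, where $m_0$ depends only on $p$. The inequalities (F1) and (F2) are called *fine* and are not part of $\mathcal K$.

The budget forms on $\mathcal K$ are $b_k-\Gamma_S-\Gamma_0$, where $b_k$ is a budget form of a copy in step $S$.

*These forms satisfy* (C2). Consider a tick of step $S$ and a copy $c'$ in another step $S'$. A term of an odd unit that occurs in $\Gamma_{S'}$ but not in $\Gamma_S$ has one of two forms.

- It is $g_i<u/u_i+v$, and $S'$ is opening step $i$.
- It is $s\le2u$, and $S$ is an opening step while $S'$ is not.

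By (2), each such term is at most $2c_G\rho_{c'}/\beta_0$. The same holds for even units. So $\Gamma_{S'}-\Gamma_S<c_G\rho_{c'}$, and (C2) follows from (T) and from (C2) for $G$.

*Three points of $\mathcal K$.* Set $x$, all $\ell_k$ and all $(\xi,\sigma,\pi,\omega)$ equal to zero. Take the $h_j$, the $e_k$ and constant polynomials $P_k$ large.

- At the first tick, put $s=u$ in the odd units and $s=0$ in the even units. Then $\Gamma_S\le c_G\rho_c/5$.
- At the last tick, make the symmetric choice.
- At a middle tick, take every $s$ small and positive. Call this point $\mathbf o$.

Choose the multiple in $\Gamma_0$, and then $\nu$, small. Then the first two points lie in $\mathcal K$ and have positive budget, and every inequality of $\mathcal K$ is slack at $\mathbf o$. We also require $\nu e_k<\lambda_1\theta_2\min(u,v)$ at all ticks, which is possible by (W).

Choose $C_*$ so that the brackets in (F1) and (F2) are positive on $\mathcal K$ at all ticks, for every choice of $\gamma$.

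A point at a tick of $S$ is *moderate* if $\Gamma_S+\Gamma_0\le3C_G\min(u,v)$. At a moderate point, (W) is slack. For an odd unit, the choice of $R$ makes $g_m\le R(1+\tau_m)$ slack in opening step $m$, and $y\ge-R$ slack at middle and closing ticks. Even units are symmetric.

## 4. Local analysis

Fix a moderate point of $\mathcal K$ at a tick, satisfying the fine inequalities, with $\eta$ small. All block heights and all $P_k(t)$ are then positive. Call a block *low* if its height is at most $\eta$ times a fixed upper bound for the bracket in (F1). A block with a tight edge is low.

**Lemma 8.** *Suppose the tick lies in a step served by a given helper. Suppose that one alarm $\mu_S$ of this helper rings and the others are negative.*

1. *Any change of $\mu_S$ can be compensated by a motion of the $P_k$ that preserves all tight inequalities of the helper.*
2. *Suppose also that the tick lies in $S$. Let $I$ be a set of tight inequalities that no nonzero motion of the helper's variables preserves. Then $I$ contains an inequality* (F2) *for $P_k(t_k(S))$ for at least two values of $k$.*

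*Proof.* Write $t_k=t_k(S)$. By (H3), $P_k(t)\ge\mu_S$ for $t\neq t_k$. So (F2) is slack for such $t$. Any other triple agrees with that of $S$ in at most one place, so (H2) is slack for the other steps, by the choice of $\nu$. Also (H4) is slack, and so is (H3) for the other steps.

For (1), add $\dot\mu_S(t-t_k)^2$ to $P_k$.

For (2), suppose $I$ contains such an inequality for no index other than $k$. Scale the polynomial $P_{k+1}-\mu_S(t-t_{k+1})^2$. This is a nonzero motion preserving the tight inequalities (H3). It affects (H2) only for $k'=k+1,k+2$.

If one of these two is tight, then $e_{k'}-\Omega_S>0$. We restore it by scaling $(e_{k'}-\Omega_S,\ \ell_{k'}-U_S)$. This preserves the tight inequalities (H1) for $S$, and those for other steps are slack by (3). The resulting motion preserves $I$, a contradiction. ∎

**Lemma 9.** *Suppose no current alarm rings. Every low block that is not current has*
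$$|w|\le D+\tfrac12,\qquad|Kw'|\ge\tfrac13,\qquad|w''|\ge\tfrac13$$
*in the normalization of its unit. At most one current block is low, and it is aligned.*

*Proof.* For a low block, (U5) holds with $z_i/\lambda_i=O(\eta)$.

In opening step $m$, low blocks lie in odd units and have $i\le m$. If $i<m$, then $\tau_i=o(1)$ and $u$ is large, so (U5) gives the bounds. The single current block, if low, has $\sigma_m\le3\theta_1+O(\eta)$. It is aligned by (U3). Closing steps are symmetric.

In a middle step, a low block that is not current has $s>2\delta$, by (S1) and (5). Then $u-w_{i,3}-\delta\ge\delta-o(1)$, and (U5) gives the bounds. A low current block has $s\le2\theta_2+O(\eta)$, so it is aligned by (U1). Two low current blocks would violate (J3) if their units were adjacent, and (P2) otherwise. ∎

**Lemma 10.** *Suppose no current alarm rings. Then there is a nonzero motion of the outer variables that preserves every tight inequality among* (U), (J), (H), (W), (F2), *and fixes the height and position of every low block that is not current.*

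*Proof.* To *scale* a unit means to scale its variables $(s,\xi,\sigma,\pi,\omega)$. This preserves the tight inequalities (U1). An alarm that is not positive occurs in no tight inequality (H3).

**Middle steps.** Call a unit *calm* if $s\le3\theta_2$. In a calm unit, (S1) gives $z_i\ge9$ for all indices except the current one. Also (U5) is slack, because $20\theta_2<\varepsilon\delta$. So in a unit that is calm or off, the only inequalities (U) that can be tight are (U1). The only alarm that can occur in a tight inequality is the current one, and this requires that the unit is not off and has $s>\theta_2$.

Suppose unit $j$ is neither calm nor off. By (P2), units $j-1$ and $j+2$ are off, unit $j+1$ has $s<\theta_2$, and the inequality (J2) containing $h_{j+1}$ is slack. All inequalities (J3) are slack. Move $h_{j+1}$. If its inequality (J1) is tight, restore it by scaling unit $j+2$. All low blocks that are not current lie in unit $j$, which has not moved.

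Now suppose every unit is calm or off. Then every low block is current. Use as parameters the four $h_j$, and one scaling for each unit with $s>0$. The conditions to preserve are:

- at most one inequality (J1) for each unit with $s>0$;
- at most one inequality (J3), since a tight one belongs to the current step and involves two units that are not off;
- at most two conditions from (J2) and from fixing positive current alarms. Indeed, by (P2) at most one current alarm is positive, and if one is, then one inequality (J2) is slack.

There are more parameters than conditions, so the motion exists.

**Opening step $m$.** Closing steps are symmetric. Work in the odd unit $j$ in which $m$ is real.

Let $J=\{i<m:z_i<1\}$. By (5) and (S2), $J$ is empty, a singleton, or a consecutive pair. In the last case $-R<y<2\kappa$. If the lower bound on $\xi$ in (U3) is tight, then $z_m\ge0$ and the choice of $\Phi$ force $J=\emptyset$.

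Let $i$ denote the real index in $J$, if there is one. By (4) and Lemma 7, the inequalities (U4)–(U6) involving an index outside $J\cup\{m\}$ are slack. The opening alarms of those indices are negative.

Since $\mu_m$ does not ring, $\sigma_m<3\theta_1+z_m/\lambda_m$. The point $w_m^*$ satisfies (U5) with margin $\frac12$ when $z_m=0$. Hence (U5) is slack for $m$.

We construct motions depending linearly and injectively on parameters $t,\dot z_m,\dot z_i$. Omit $t$ if $\sigma_m=0$, and omit $\dot z_i$ if there is no $i$.

- Move $h,y,\xi$ to produce $\dot z_m$ and $\dot z_i$, while fixing the height of any dummy in $J$. When $|J|=2$ this is possible because $N^l$ is strictly convex in $l$, while the slope of $\varphi_l$ is affine and nonconstant in $l$. When $|J|=1$, keep $y$ fixed. When $J=\emptyset$, keep $y$ and $\xi$ fixed.
- Change $(\sigma_m,w_m-w_m^*)$ by $t$ times itself.
- One degree of freedom remains in each pair $(\pi_k,\omega_k)$. Treat $k=3$ first. If there is no $i$, or $\pi_k$ is at its bound, keep $\pi_k$ fixed. Otherwise preserve the tight inequality (U5) bounding $w_{i,k}$ if there is one, and keep $w_{i,k}$ fixed if there is none.

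If $\mu_i$ rings, then $\mu_m<0$ by Lemma 7(3), and Lemma 8(1) absorbs any change of $\mu_i$. The remaining conditions are to preserve:

- (a) the inequality (U6) for $(i,m)$, if it is tight;
- (b) an opening alarm that is positive but does not ring;
- (c) a tight inequality (U5) for $w_{i,k}$ with $\pi_k$ at its bound;
- (d) the height $z_i$, if block $i$ is low.

Items (b)–(d) give at most one condition in total. To see this, recall that at most one of $\mu_i,\mu_m$ is nonnegative. In case (c), $z_i/\lambda_i$ is within $3D$ of $10^kD$. This determines $k$, excludes (d), and makes $\mu_i$ ring, which excludes (b). In case (d), $\mu_i$ also rings, and no $\pi_k$ is at its bound. So $\dot z_i=0$ gives $\dot w_i=0$, as required.

Condition (a) can occur only if $i$ exists and $\sigma_m>0$. If there is no $i$ and $\sigma_m=0$, there are no conditions at all. In every case the parameters outnumber the conditions.

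Finally, restore (J1) for unit $j-1$ by moving $h_{j-1}$. If (J1) for unit $j$ is tight, restore it by scaling unit $j+1$. Both of these units are off, so by (P1) no other tight inequality is affected. ∎

## 5. Proof of Theorem 2

### The new corridor

Write $\mathbf p$ for the vector consisting of $x$, the outer variables and the time. Write each inequality of $\mathcal K$, and each fine inequality, as $F(\mathbf p)\ge0$ with $F(\mathbf o)=1$. This is possible for small $\eta$. Then
$$\zeta\ge-F(\mathbf p)\iff F(\mathbf p+\zeta\mathbf o)\ge0.\tag{6}$$

We now write formulas with $u+v=1$. Each fine form is a perturbation of a form of $\mathcal K$, from (U4) or (H4). Choose $C_1$, independent of $\eta$ and $\gamma$, so that the two differ by at most $(C_1-1)\eta$ near the tick slices of $\mathcal K$.

Choose $C_2$ so that distance $(C_1+1)/C_2$ counts as close in (K). Put $\Omega'_S=C_2(C-\Omega_S)$, with $C$ large enough that these forms are positive at all ticks.

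Add two variables $\ell,\chi$, for a total dimension of $d+170$. The new corridor has the following data.

- **Pieces:** $-F$ for every form $F$ above, and $\eta\chi+\eta^2\psi(\ell,v)$ for every clock form $\psi$.
- **Main walls:** $F+\eta\Omega'_S\ge0$, for every step $S$ and every form $F$ of $\mathcal K$.
- **Clock walls:** $-C_3\le\chi\le\Omega'_S+C_1-C_2|\ell-U_S|$, for every step $S$.
- **Budget forms:** those of §3.6, minus $\Gamma_1$.

Here $\Gamma_1$ is a small positive multiple of $C_4-\chi$, where $C_4$ bounds $\chi$ from above at all ticks. Then $C_3$ is chosen so that $\chi=-C_3$ implies $\Gamma_1>3C_G$. These constants are independent of $\eta$.

At the ticks, the slices defined by the main walls lie within $O(\eta)$ of those of $\mathcal K$. So (C2) persists for small $\eta$. The first two points of §3.6, with $\ell=U_S$ and $\chi=0$, give (C1).

The parameters satisfy $L'=5MHL$ and
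$$n'\le4MHn+(24p+1)(HL+2)+5MHa+m_0,\qquad a'\le(5M+1)(5MHa+m_0+2).$$
For large $H$ these give the bounds in Theorem 2. It remains to choose $\gamma$ and prove (C3).

### Choice of $\gamma$

Fix $\eta$ small enough for all the estimates in this paper. They are uniform in $\gamma$.

Call an inequality of the new lifted system *outer* if it is not a main wall and does not come from the tube or from (F1). Outer inequalities involve neither $x$ nor $\gamma$.

For each tick and each set of outer inequalities, consider the affine space on which they all hold with equality, in the space variables other than $x$. Map it affinely to the data
$$\big(z/\eta-C_*(u+v),\ Kw',\ w''\big)$$
of all blocks, evaluated at $\mathbf p+\zeta\mathbf o$. For each block, scale the tick as in its unit. The number of resulting subspaces is bounded in terms of $p,H,L$. Choose $\gamma$ by Lemma 5.

### Proof of (C3)

Suppose a rigid set $I$ is tight at admissible points of two different ticks. Consider either point, at a tick of copy $c$ in step $S$.

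Let $B$ be the maximum of $b_c$ on the slice of the tube. Admissibility gives
$$b_c(x)\ge-B-O(\eta),\qquad\Gamma_S+\Gamma_0+\Gamma_1\le2B+O(\eta).\tag{7}$$
In particular $\chi>-C_3$. By (3), all walls indexed by steps other than $S$ are slack. Since $I$ contains a piece, $\zeta=O(\eta)$.

**Case 1: $I$ contains a main wall.** Then both ticks lie in the same step $S$, and $\zeta\ge\eta\Omega'_S$ at both points.

Suppose $I$ contains no clock piece. Rigidity in $(\ell,\chi)$ then forces $\chi=\Omega'_S+C_1$. So $\zeta\ge\eta(\Omega'_S+C_1)-O(\eta^2)$, which exceeds every piece $-F$. Then $I$ contains no piece at all, which is impossible.

Hence one clock piece is tight at both points, and its clock form is maximal at both. At both points $\chi\ge\Omega'_S-O(\eta)$, so $|\ell-U_S|\le(C_1+1)/C_2$. This contradicts (K).

From now on $I$ contains no main wall. By (6), (7) and (T), the point $\mathbf p+\zeta\mathbf o$ is a moderate point of $\mathcal K$ satisfying the fine inequalities. Its time is within $O(\eta)$ of the tick, so Section 4 applies to it.

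**Case 2: a current alarm rings at one of the two points.** Let $S$ be its step. By Lemmas 7(3) and 8(2), for some $k$ the set $I$ contains inequalities (F2) for both $P_{k-1}(t_{k-1}(S))$ and $P_k(t_k(S))$. These two values are then $O(\eta)$ at both points. By (H1) and (H2), $|\ell_k-U_S|=O(\eta)$ at both points. The same clock form is maximal at both, contradicting (K).

**Case 3: no current alarm rings at either point.** At either point, split $I$ into four parts: the outer inequalities $I_{\rm out}$, the tube inequalities $I_{\rm tube}$, the edges $I_{\rm cur}$ of current blocks, and the edges $\mathcal E$ of the other blocks.

Let $V$ be the affine space defined by $I_{\rm out}$ in the space variables other than $x$. Rigidity gives
$$d+\dim V\le|I_{\rm tube}|+|I_{\rm cur}|+|\mathcal E| .$$
By Lemma 10, the map from $V$ to the data of the blocks meeting $\mathcal E$ is not injective. By Lemmas 9 and 5, $\mathcal E$ has at most five edges in each block, and $|\mathcal E|\le\dim V-1$. Therefore
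$$|I_{\rm tube}|+|I_{\rm cur}|\ge d+1 .$$

By (T), $I_{\rm tube}$ consists of walls of the current copy $c$. By Lemmas 9 and 6, $I_{\rm cur}$ lies in a single block, at the vertex labelled $c$. Its edges therefore correspond to distinct pieces of $G$.

Lemma 6 and (7) now let us apply Lemma 4(2), taking $\bar\zeta$ large if $I_{\rm cur}$ is empty. The inequalities of $G$ corresponding to $I_{\rm tube}\cup I_{\rm cur}$ are independent, and hence rigid. They are all tight at an admissible point of the corresponding tick of $G$.

We claim that the two ticks belong to the same copy. This is clear if $I_{\rm tube}\ne\emptyset$. Otherwise $I$ contains at least $d+1\ge6$ edges of one block. That block must be current at both points. Two of its edges determine their common vertex, and hence the copy.

So $I_{\rm tube}\cup I_{\rm cur}$ is the same set at both points. We have found a rigid set of $G$ that is tight at admissible points of two different ticks. This contradicts (C3) for $G$, and completes the proofs of Theorems 2 and 1. ∎
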